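\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\tl}{\tilde}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\hm}{\operatorname{hm}}

\begin{document}
\title[Siegel disks of dissipative H\'enon maps]{Siegel disks of strongly dissipative H\'enon maps with typical rotation numbers}
\author{Claude}
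\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for almost every rotation number, and for every rotation number of bounded type, the Siegel disk of a quadratic complex H\'enon map with a sufficiently small Jacobian is bounded by a Jordan curve. The linearization extends homeomorphically to this curve, and the extension is not $C^1$. This was known for the golden mean, by a computer-assisted proof. Our argument combines a Newton scheme, which reduces the dynamics near the Siegel disk to one variable, with quasiconformal surgery. It applies to small holomorphic perturbations of the quadratic recurrence of any finite order.
\end{abstract}

\section{Preliminaries}
\subsection{Introduction}

The question behind this paper is what the boundary of a Siegel disk looks like in two complex variables. In one variable, the basic example is
$$P(z)=\lambda z+z^2,\qquad \lambda=e^{2\pi i\theta},\quad \theta=[a_1,a_2,\dots]\in(0,1)\setminus\mathbb Q .$$
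If $\theta$ is of bounded type, that is, $\sup a_n<\infty$, then the work of Douady, Ghys, Herman and \'Swi\k{a}tek shows that the Siegel disk $\Delta$ of $P$ is bounded by a quasicircle through the critical point \cite{Dou,Sw}. Petersen and Zakeri \cite{PZ} proved that $\partial\Delta$ is a Jordan curve through the critical point for almost every $\theta$.

A quadratic H\'enon map which has a fixed point with multipliers $\lambda$ and $\mu$ is affinely conjugate to
\begin{equation}\label{henon}
H_{\lambda,\mu}(x,y)=\big(P(x)+\mu(x-\lambda y),\;x\big).
\end{equation}
Suppose that $\theta$ is Diophantine and $0<|\mu|<1$. The Fatou component of the origin is then the image of a biholomorphism $\phi$, defined on $\DD\times\CC$, which conjugates $(\zeta,w)\mapsto(\lambda\zeta,\mu w)$ to $H_{\lambda,\mu}$; see \cite{BS,MNTU}. The set $\Delta_{\lambda,\mu}=\phi(\DD\times\{0\})$ is the \emph{Siegel disk} of the H\'enon map. Its boundary is $\ov{\Delta_{\lambda,\mu}}\setminus\Delta_{\lambda,\mu}$. One would like to know whether this is a Jordan curve. The one-dimensional proofs do not carry over, since they deform the conformal structure of the phase space.

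Gaidashev, Radu and Yampolsky \cite{GRY} gave a positive answer for $\theta=(\sqrt5-1)/2$ and small $\mu$, and showed that the conjugacy on the boundary is not $C^1$. The geometry of this curve was studied further in \cite{YY,Yang}. The proof in \cite{GRY} relies on the computer-assisted hyperbolicity theorem of \cite{GY2}. It extends to eventually periodic continued fractions, provided that the corresponding periodic point of renormalization of pairs is hyperbolic. For a different operator, such hyperbolicity was established by Dudko, Lyubich and Selinger \cite{DLS}. An argument based on a periodic point of renormalization reaches only countably many $\theta$, and we know of no result for other rotation numbers.

Let $\cA$ be the set of irrational $\theta\in(0,1)$ such that
$$\log a_n=O(n^\gamma)\quad\text{for some }\gamma<1/2 .$$
It contains all numbers of bounded type. It has full measure, since $a_n=O(n^2)$ for almost every $\theta$. We prove in Theorem~\ref{th:henon} that \emph{for every $\theta\in\cA$ and all sufficiently small $\mu$, the boundary of $\Delta_{\lambda,\mu}$ is a Jordan curve, on which $H_{\lambda,\mu}$ is conjugate to the rotation by a homeomorphism which is not $C^1$}. The bound on $\mu$ depends on $\theta$.

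Our starting point is the way in which Gaidashev and Yampolsky \cite{GY1} pass from two variables to one in their study of critical invariant circles. They use a nonlinear change of coordinates, modeled on \cite{dCLM}, to square the size of the two-dimensional part of a map. A finite-dimensional correction, determined by conditions at the critical point, then returns the map to a manageable class. We keep both features, but we do not use hyperbolicity of renormalization. There are two steps.
\begin{enumerate}
\item We regard (\ref{henon}) as a recurrence with a delay. A change of variables involving earlier terms of the sequence squares the size of the delayed part. The obstructions are finitely many conditions at the preimages of the critical point, and we remove them by interpolation (\S\ref{sec:newton}).
\item The price is that the one-dimensional map changes, by a function defined only in a very thin neighborhood of the Siegel disk. We approximate this function by a global one which is holomorphic except in a set that every orbit visits a bounded number of times. The new map is then quasiconformally conjugate to $P$ (\S\ref{sec:oned}).
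\end{enumerate}
The first step is a Newton scheme of KAM type. The second uses Shishikura's surgery principle \cite{Sh}, and approximation in the manner of Runge and Walsh. The only deep input is the theorem of \cite{PZ} on the polynomial $P$ itself.

\subsection{Conventions and classical estimates}
We fix $\theta\in\cA$. Unless stated otherwise, constants, denoted by $C$, depend only on $\theta$. We write $B(z,r)$ for a disk and set $\DD_r=B(0,r)$. The denominators of the convergents of $\theta$ satisfy $q_{n+1}\le Cq_n^2$. Therefore
\begin{equation}\label{dioph}
|\lambda^j-1|\ge 1/(Cj^2)\quad(j\ge1),
\end{equation}
and $\ell$ consecutive powers of $\lambda$ cut the unit circle into arcs of length at most $C\ell^{-1/2}$.

\begin{defn}
A function $M\ge1$ on $[10,\infty)$ is \emph{moderate} if $M(x)\le\exp((\log x)^A)$, with $A$ depending only on $\theta$. A quantity is \emph{moderately small} in terms of $\delta$ if it can be taken equal to $1/M(1/\delta)$ with $M$ moderate. A map is \emph{tame} if there is a moderate $M$ such that points at distance at most $1/M(x)$ are sent to points at distance at most $1/x$.
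\end{defn}

Products and compositions of moderate functions are moderate. Compositions of tame maps are tame, and so are H\"older maps.

Let $\hm(z,A,\Omega)$ be the harmonic measure of $A$ in $\Omega$ seen from $z$. We use two standard estimates for it; see \cite{GM,AIM}.

\emph{Beurling's estimate.} If a continuum crosses the annulus $r<|z-x|<R$, then a Brownian path crosses this annulus, in either direction, before hitting the continuum with probability at most $C(r/R)^{1/2}$.

\emph{Mori's estimate.} Under a $2$-quasiconformal map between Jordan domains, a boundary arc of harmonic measure $m$ goes to an arc of harmonic measure at most $Cm^{1/2}$.

We also need Siegel's theorem in a quantitative form.

\begin{lem}\label{siegel}
Let $1/2\le r\le1$ and let $s$ be small. Suppose that $\chi(\zeta)=\lambda\zeta+O(\zeta^2)$ is holomorphic in $\DD_r$ and $|\chi(\zeta)-\lambda\zeta|\le s^6$. Then the orbits of $\chi$ which start in $\DD_{r-s/2}$ stay in $\DD_r$.
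\end{lem}
\begin{proof}
This is the usual iteration \cite[\S28]{Ar}. If $|\chi-\lambda\zeta|\le\eta$, then by (\ref{dioph}) the equation $u(\lambda\zeta)-\lambda u(\zeta)=\chi(\zeta)-\lambda\zeta$ has a solution with $|u|\le C\eta\sigma^{-3}$ in $\DD_{r-\sigma}$. Conjugating by $\mathrm{id}+u$ reduces the error to $C\eta^2\sigma^{-4}$ in $\DD_{r-3\sigma}$. With $\sigma=2^{-j}s/100$ at step $j$, the conjugacies converge in $\DD_{r-s/8}$ to a linearization which is $O(s^3)$-close to the identity.
\end{proof}

\subsection{The Siegel disk of the quadratic polynomial}
By \cite{PZ}, the Riemann maps of $\Delta$ and of its exterior extend to homeomorphisms
$$h:\ov\DD\to\ov\Delta,\qquad \psi:\hat\CC\setminus\DD\to\hat\CC\setminus\Delta .$$
We normalize them so that $\psi(\infty)=\infty$, $h(\lambda\zeta)=P(h(\zeta))$, and $h(1)=-\lambda/2$ is the critical point. Set $p_j=h(\lambda^j)$ for $j\in\ZZ$.

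\begin{prop}\label{tame}
The maps $h^{\pm1}$ and $\psi^{\pm1}$ are tame in the spherical metric.
\end{prop}

For $\theta$ of bounded type they are H\"older, because $\Delta$ is a quasidisk. The general case is deduced from \cite{PZ} in Appendix~\ref{app}.

\subsection{Models and their orbits}
For a smooth function $r:\CC\to\CC$ with $r(0)=0$, put $\|r\|=\sup(|Dr|+|D^2r|)$.

\begin{defn}
A \emph{model} is a smooth map $F:\CC\to\CC$ with $\|F-P\|\le1/100$, of the form $F=\Phi\circ P\circ\Phi^{-1}$, where $\Phi$ is $2$-quasiconformal, fixes $0$, and is conformal in $\Delta$. We also require $F$ to be holomorphic near the set $K=K_F=\Phi(\ov\Delta)$.
\end{defn}

For a model we write
$$h_F=\Phi\circ h,\qquad c_j=h_F(\lambda^j),\qquad c=c_0,\qquad N(\delta)=\{z:\dist(z,K)<\delta\}.$$
We have $F'(c)=0$, and hence $1.9|z-c|\le|\partial F(z)|\le2.1|z-c|$ for all $z$. Since $\Phi$ fixes $0$ and $\Phi(p_0)=c$ is close to $p_0$, the maps $\Phi^{\pm1}$ are $1/2$-H\"older on bounded sets, uniformly over all models. Thus $h_F^{\pm1}$ are uniformly tame. All bounded orbits of $F$ lie in $\DD_{2.1}$. The estimates below are uniform in $F$.

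\begin{lem}\label{orbits}
There is a moderate function $\Lambda=\Lambda(k)\ge100k$ such that the following holds for every orbit $z_t=F^t(z_0)$ in $K$ and every $1\le j\le k$.
\begin{itemize}
\item[(a)] At most one of $z_0,\dots,z_k$ lies in $B(c,1/\Lambda)$. If numbers $\alpha_t\ge0$ satisfy $\big|\alpha_t-|F'(z_t)|\big|\le1/\Lambda$, then
$$\Lambda^{-1}\min_{0\le t<j}\alpha_t\le\prod_{0\le t<j}\alpha_t\le\Lambda .$$
\item[(b)] If $\rho\le1/\Lambda$, $|y_0-z_0|\le\rho$, and $|y_{t+1}-F(y_t)|\le\rho$ for $t<j$, then $|y_j-z_j|\le\Lambda\rho$.
\item[(c)] $|z_j-c|\ge|z_0-c_{-j}|/\Lambda$.
\end{itemize}
\end{lem}
\begin{proof}
Each statement remains true when $\Lambda$ is increased. Let $z_0=h_F(\zeta)$. By (\ref{dioph}) and the tameness of $h_F^{-1}$, there is $d$, moderately small in terms of $1/k$, such that at most one $z_t$ lies in $B(c,d)$. Choose a moderately small $s$ so that $z_t'=h_F((1-s)\lambda^t\zeta)$ is within $d/(10k)$ of $z_t$.

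Consider a block of consecutive times not containing the exceptional one. If $\Lambda\ge10k/d$, then over this block the products of $\alpha_t$ and of $|F'(z'_t)|$ agree up to a bounded factor. The latter product is a ratio of two values of $|h_F'|$ on a circle of radius at most $1-s$. By Koebe's theorem it lies between $s^4/C$ and $Cs^{-4}$. There are at most two maximal blocks, so (a) follows.

For (b), the errors $e_t=|y_t-z_t|$ satisfy $e_{t+1}\le(|F'(z_t)|+3e_t)e_t+\rho$. By (a) and induction, $e_j\le(k+1)\Lambda\rho$ as long as $3(k+1)\Lambda\rho\le1/\Lambda$. Now increase $\Lambda$.

In (c), we may assume that $|z_j-c|$ is below any prescribed moderately small bound. By tameness, we may then assume that $e_t=|z_t-c_{t-j}|\le1/(10\Lambda)$ for all $t\le j$. We have $e_{t+1}\ge(|F'(c_{t-j})|-3e_t)e_t$, and for $t<j$ the coefficient is at least $1/\Lambda$. So (a) gives $e_j\ge e_0/\Lambda^2$.
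\end{proof}

\section{Stability of the Siegel disk in one dimension}\label{sec:oned}

We show here that a perturbation defined only near $K$ can be replaced, with a very small error, by a global perturbation which is harmless for surgery.

\begin{thm}\label{th:barrier}
There is a moderate function $M$ with the following property. For every model $F$ and every small $\delta$, there are a number $\rho\in[1/M(1/\delta),\delta]$ and open sets $Z\subset\DD_3$ and $V\subset K$, with $0\in V$, such that:
\begin{itemize}
\item[(i)] $\dist(Z,K)\ge\rho$ and $\dist(V,\partial K)\ge\rho$.
\item[(ii)] Suppose that $G:\CC\to\CC$ is holomorphic in $V$, that $G(z)=\lambda z+O(z^2)$, and that $|G-F|\le\rho$ in $\DD_{10}$. Then every orbit of $G$ visits $Z$ at most $1/\rho$ times, and the orbits starting near $0$ stay in $V$.
\item[(iii)] Suppose that $g(z)=O(z^2)$ is holomorphic in $N(2\delta)$ and $|g|\le1$. Then there is a smooth function $r(z)=O(z^2)$ on $\CC$, holomorphic outside a compact subset of $Z$, such that
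$$\|r\|\le\rho^{-5},\qquad |g-r|\le e^{-1/(3\delta)}\ \text{ in }N(\rho).$$
\end{itemize}
\end{thm}

We call $(Z,V,\rho)$ a \emph{barrier} for $F$ at scale $\delta$. The proof occupies \S\S\ref{ss:pull}--\ref{ss:approx}. It involves a finite list of parameters, each moderately small in terms of the preceding ones, and hence in terms of $\delta$.

\subsection{Construction of the barrier}\label{ss:pull}
Set $\tau=\delta^4$ and $\Psi(w)=\psi(e^{-2\pi iw})$ for $\operatorname{Im}w\ge0$. For $\ell\in\mathbb N$, the critical values of $P^\ell$ are $p_1,\dots,p_\ell$. We call their preimages under $\Psi$ \emph{marked points}. The points $p_0,p_{-1},\dots,p_{1-\ell}$ are critical for $P^\ell$, and cut $\partial\Delta$ into $\ell$ open arcs $T$. Each arc $T'=P^\ell(T)$ has a $\Psi$-lift $I_T$, which is an interval between consecutive marked points. Choose $1/\ell$ moderately small so that
$$\diam\Phi(T)\le\tau^2,\qquad |I_T|\le\tau^2\qquad\text{for all }T.$$

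Let $Q_T$ be the upper half-disk of radius $1/4$ centered at the midpoint of $I_T$. Let $g_T$ be the branch of $P^{-\ell}$ on $\Psi(Q_T)$ which extends across $T'$ and sends $T'$ to $T$. It extends continuously and injectively to the closure. The map
$$\gamma_T=\Phi\circ g_T\circ\Psi$$
is an embedding of $\ov Q_T$. It is $2$-quasiconformal in $Q_T$, and $\gamma_T(Q_T)\cap K=\emptyset$.

\begin{lem}\label{monodromy}
Let $\tl y$ be a real point of $\ov Q_T\setminus\ov I_T$ which is not marked, and let $y=\Psi(\tl y)$. Then $g_T(y)\notin\ov\Delta$.
\end{lem}
\begin{proof}
Suppose otherwise. Join a point of $T'$ to $y$ by an arc in $\Psi(Q_T)$, and by another arc in $\Delta$. The two arcs bound a Jordan domain $D$, which contains an endpoint $p_l$ of $T'$. Lift the first arc by $g_T$, and the second by $(P^\ell|_{\ov\Delta})^{-1}$. The lifts have the same endpoints. They form a Jordan curve which $P^\ell$ maps homeomorphically onto $\partial D$. By the Argument Principle, $P^{-\ell}$ has a univalent branch on $D$, and this branch agrees with $(P^\ell|_{\ov\Delta})^{-1}$ on $D\cap\Delta$. It therefore sends $p_l$ to the critical point $p_{l-\ell}$, which is impossible.
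\end{proof}

Consider the Jordan domains
$$\Sigma_T=\{w\in Q_T:\hm(w,I_T,Q_T)>\tau\}.$$
By comparison with the half-plane, $\Sigma_T$ lies in a disk of radius $|I_T|/(2\sin\pi\tau)$ whose boundary passes through the endpoints of $I_T$. Hence $\diam\Sigma_T\le C\tau$, and a real point at distance $x$ from $I_T$ is at distance at least $\tau x/C$ from $\Sigma_T$. We choose a moderately small $\eta$, with $\ell\eta^{1/4}\le\tau$, so that:
\begin{itemize}
\item[(A)] $\Sigma_T$ is at distance at least $\eta^{1/2}$ from all marked points other than the endpoints of $I_T$;
\item[(B)] $\gamma_T$ maps the $\eta^{1/2}$-neighborhoods in $\ov Q_T$ of these endpoints into the disks $B_j=B(c_{-j},\delta\tau^2/\ell^2)$, $0\le j<\ell$.
\end{itemize}
For (A), note that the spacing of the critical values, and of the marked points, has a moderately small lower bound. For (B), take a disk centered at $p_l$ which contains no other critical value. Each component of its preimage under $P^\ell$ covers it with degree at most two. So the corresponding component over a much smaller concentric disk is surrounded, within a bounded region, by an annulus of at least half the modulus. Its diameter is thus bounded by a constant times the square root of the ratio of the radii.

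Call $y=\Psi(\tl y)$ \emph{good} for $T$ if $\tl y\in\ov Q_T\setminus I_T$ is real and is at distance at least $\eta$ from every marked point. Let $x$ be the $\Psi$-image of the midpoint of $I_T$. There is a moderately small $d_0$ such that neither $B(x,d_0)$ nor $B(y,d_0)$, for good $y$, contains a critical value. Let $g_y$ be the branch of $P^{-\ell}$ on $B(y,d_0)$ with $g_y(y)=g_T(y)$. Set $g_{y,j}=P^{\ell-j}\circ g_y$, which is a branch of $P^{-j}$.

\begin{lem}\label{good}
There are moderately small $d_1$ and $d<d_0$ such that for every good $y$,
$$|g_{y,j}'(y)|\ge d_1\quad(0\le j\le\ell),\qquad g_y(B(y,d))\cap\ov\Delta=\emptyset .$$
\end{lem}
\begin{proof}
Let $g=P^{\ell-j}\circ g_T$. Since $g(x)\in\ov\Delta$, Lemma~\ref{orbits}(a) gives $|g'(x)|\ge1/\Lambda(\ell)$. Choose a moderately small $u$ such that $\Psi$ maps vertical segments of height $u$, based on the real line, to sets of diameter less than $d_0/2$. Let $\tl x$ be the midpoint of $I_T$. By Koebe's theorem, $|g'|$ changes by a bounded factor from $x$ to $\Psi(\tl x+iu)$, and also from $\Psi(\tl y+iu)$ to $y$.

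Both $\Psi$ and $g\circ\Psi$ are univalent in the half-disk of radius $1/2$ concentric with $Q_T$. The hyperbolic distance between $\tl x+iu$ and $\tl y+iu$ in this half-disk is at most $C\log(1/u)$. So $|g'|$ changes between the corresponding points by a factor of at most $u^{-C}$. This proves the first claim.

Since $h^{\pm1}$ are tame, we can choose $d$ so that each $y'\in B(y,d)\cap\ov\Delta$ is joined to $y$ by a path in $B(y,d_0)\cap\ov\Delta$. If $g_y(y')\in\ov\Delta$, then $y'\in\ov\Delta$, and uniqueness of path lifting gives $g_y(y)\in\ov\Delta$. This contradicts Lemma~\ref{monodromy}.
\end{proof}

For $0<s\ll s_1$ and a good point $y=h(\zeta)$, let
$$A_y=\{h(r\zeta):1-s_1\le r\le1-2s\}.$$
Fix a moderately small $s_1$ so that $A_y\subset B(y,d/4)$. By Koebe's theorem, $\diam A_y\ge s_1^2/C$ when $s$ is moderately small. Lemma~\ref{good} then gives a moderately small $d_2$, independent of $s$, such that
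$$\diam\Phi(g_y(A_y))\ge d_2,\qquad \dist\big(\Phi(g_y(B(y,d/4))),K\big)\ge d_2 .$$
The map $g_y$ is bounded on $B(y,d)$. So, by the Schwarz Lemma and tameness, we can fix a moderately small $s$ such that
\begin{equation}\label{near}
\dist\big(\Phi(g_y(y)),\Phi(g_y(A_y))\big)\le\tau^2d_2 .
\end{equation}
Define
$$Y=\bigcup_T\ \bigcup_{y\text{ good for }T}\Phi(g_y(A_y)),\qquad Z=\{z:\dist(z,Y)<\rho\},\qquad V=h_F(\DD_{1-s}).$$
The set $Y$ is compact, and is a union of nondegenerate continua. Property (i) holds when $\rho$ is moderately small.

\begin{proof}[Proof of Theorem~\ref{th:barrier}(ii)]
Take $r_0=s^2/C$, so that for $y'\in A_y$ the disk $B(y',2r_0)$ lies in $B(y,d/2)\cap h(\DD_{1-3s/2})$. Put
$$W_i=g_{y,\ell-i}\big(B(y',(1+i/\ell)r_0)\big),\qquad 0\le i\le\ell .$$
By Lemma~\ref{good} and Koebe's theorem, $W_0$ contains a disk of radius $d_1r_0/C$ around $g_y(y')$. Likewise, $P(W_i)$ is at distance at least $d_1r_0/(C\ell)$ from the complement of $W_{i+1}$. The map $\Phi^{-1}$ takes orbits of $G$ in $\DD_{10}$ to pseudo-orbits of $P$ with errors at most $C\rho^{1/2}$. Hence, for moderately small $\rho$,
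$$G^\ell(Z)\subset h_F(\DD_{1-3s/2}).$$
The map $h_F^{-1}\circ G\circ h_F$ is within $C\rho/s$ of the rotation in $\DD_{1-s}$. By Lemma~\ref{siegel}, the orbits starting in $h_F(\DD_{1-3s/2})$ stay in $V$, which is disjoint from $Z$. So an orbit visits $Z$ at most $\ell\le1/\rho$ times.
\end{proof}

\subsection{The barrier shields the Siegel disk}
Let $v$ be the continuous function on $\hat\CC$ which equals $1$ on $K$, equals $0$ on $Y$, and is harmonic elsewhere. It is subharmonic outside $K$.

\begin{prop}\label{shield}
We have $v\le\delta$ outside $N(\delta)$. If $\rho$ is moderately small, then $v\ge1/2$ on $\ov{N(2\rho)}$.
\end{prop}
\begin{proof}
The second claim is Beurling's estimate for the continuum $K$, since $\dist(Y,K)\ge d_2$. Beurling's estimate and (\ref{near}) also give
\begin{equation}\label{vgood}
v(\Phi(g_T(y)))\le C\tau\quad\text{for every good }y .
\end{equation}

Let $u_j$ be the harmonic measure of $\ov B_j$ in $\hat\CC\setminus(K\cup\ov B_j)$, extended by $1$ to $\ov B_j$. The function $u=\sum_{j<\ell}u_j$ is superharmonic outside $K$. By Beurling's estimate, $u\le C\tau$ outside $N(\delta)$. We claim that
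\begin{equation}\label{lens}
(v-u)(\gamma_T(w))\le C\sqrt\tau\quad\text{for }w\in\partial\Sigma_T\cap Q_T .
\end{equation}
If $w$ is within $\eta^{1/2}$ of an endpoint of $I_T$, then $u(\gamma_T(w))\ge1$ by (B), and the claim holds. Otherwise, by (A), $w$ is at distance at least $\eta^{1/2}$ from every marked point. Seen from $w$ in $Q_T$:
\begin{itemize}
\item the interval $I_T$ has harmonic measure $\tau$;
\item the semicircle has harmonic measure at most $C\tau$;
\item each of the at most $\ell$ intervals of radius $\eta$ around marked points has harmonic measure at most $C\eta^{1/2}$.
\end{itemize}
By Mori's estimate, the images of these arcs have total harmonic measure at most $C\sqrt\tau+C\ell\eta^{1/4}$ in $\gamma_T(Q_T)$. On the rest of the boundary of this domain, (\ref{vgood}) holds. Since $v\le1$ is subharmonic in the domain, (\ref{lens}) follows.

Let $\Omega$ be the complement of $K\cup\bigcup_T\gamma_T(\ov\Sigma_T)$. Near a point of $T$, the map $P^\ell$ is a homeomorphism which preserves both sides of $\partial\Delta$. So, near a point of $\Phi(T)$, the exterior of $K$ is contained in $\gamma_T(\Sigma_T)$. Thus $\partial\Omega$ consists of points covered by (\ref{lens}) and of some of the finitely many points $c_{-j}$. A finite set is negligible in the Maximum Principle for functions bounded above. Hence $v-u\le C\sqrt\tau$ in $\Omega$.

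Finally, $\gamma_T(\Sigma_T)$ is bounded by $\Phi(\ov T)$ and an arc on which (\ref{lens}) holds. At a point $z$ of this domain we therefore have
$$(v-u)(z)\le C\sqrt\tau+\hm(z,\Phi(T),\hat\CC\setminus K).$$
If $z\notin N(\delta)$, the last term is at most $C(\tau^2/\delta)^{1/2}$. Altogether, $v\le C\sqrt\tau=C\delta^2\le\delta$ outside $N(\delta)$.
\end{proof}

\subsection{Approximation}\label{ss:approx}
\begin{proof}[Proof of Theorem~\ref{th:barrier}(iii)]
Let $\nu$ be a complex measure on $\ov{N(\rho)}$ of total variation at most one. Set
$$\hat\nu(w)=\int\frac{d\nu(z)}{z-w},\qquad m=\max_Y|\hat\nu|.$$
Outside $N(2\rho)$ the function $\hat\nu$ is holomorphic and bounded by $1/\rho$. By Proposition~\ref{shield} and the Maximum Principle,
$$\log|\hat\nu|\le\log m+2v\log\frac1{\rho m}\quad\text{outside }N(2\rho).$$
Therefore $|\hat\nu|\le\rho^{-2\delta}m^{1-2\delta}\le2m^{1-2\delta}$ outside $N(\delta)$, for small $\delta$.

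Take a cutoff function $\kappa$, supported in $N(2\delta)$ and equal to $1$ on $N(\delta)$, with $|\nabla\kappa|\le C/\delta$. The Cauchy--Pompeiu formula for $\kappa g$ gives, with $B=C/\delta$,
$$\Big|\int g\,d\nu\Big|=\frac1\pi\Big|\int g\,\bar\partial\kappa\,\hat\nu\,dA\Big|\le Bm^{1-2\delta}\le eBm+eBe^{-1/(2\delta)} .$$
For the last inequality, consider separately $m\ge e^{-1/(2\delta)}$ and $m<e^{-1/(2\delta)}$.

Consider the Cauchy transforms of measures on $Y$ of total variation at most $eB$. They form a compact, convex and balanced subset of $C(\ov{N(\rho)})$, whose support function at $\nu$ is $eBm$. By the Hahn--Banach Theorem, one of these transforms is within $eBe^{-1/(2\delta)}$ of $g$.

Convolve this transform with a radial bump function supported in $\DD_{\rho/2}$. This does not change it outside the $\rho/2$-neighborhood of $Y$. Its first two derivatives become bounded by $CB\rho^{-3}$. Its $1$-jet at $0$ is $O(Be^{-1/(2\delta)})$, because that of $g$ vanishes. Subtracting this jet gives $r$.
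\end{proof}

\subsection{Straightening}
\begin{prop}\label{straight}
Let $E_0$ be large and $E_{i+1}\ge E_i^2$. Let $F_0=P,F_1,\dots,F_n$ be models. For $0\le i\le n$, let $(Z_i,V_i,\rho_i)$ be a barrier for $F_i$ with $\rho_i\ge\exp(-E_i^{1/3})$. Suppose that $F_{i+1}=F_i+r_i$, where $r_i(z)=O(z^2)$ is smooth, is holomorphic outside a compact subset of $Z_i$, and satisfies $\|r_i\|\le e^{-E_i/2}$. Then $F_{n+1}$ is a model, and
$$\sup|h_{F_{n+1}}-h_{F_n}|\le e^{-E_n/5}.$$
\end{prop}
\begin{proof}
By induction, $|h_{F_j}-h_{F_i}|<\rho_i$ for $i\le j\le n$. Hence $K_{F_j}$ is disjoint from $Z_i$, and it contains $V_i$ by a winding number argument. It follows that $V_i\cap Z_j=\emptyset$ for all $i,j\le n$.

Consider $G_\sigma=F_n+\sigma r_n$ for $|\sigma|\le e^{E_n/4}$. We have $\|G_\sigma-F_i\|\le2e^{-E_i/4}$, and $G_\sigma$ is holomorphic in $V_i$. So Theorem~\ref{th:barrier}(ii) applies to $G_\sigma$ for every $i\le n$. On $Z_i$ we have $|\partial G_\sigma|\ge\rho_i$. The Beltrami coefficient of $G_\sigma$ is therefore bounded by $\sum_ie^{-E_i/5}\mathbf 1_{Z_i}$. Its sum along any orbit is at most $\sum_ie^{-E_i/5}/\rho_i$, which is small. Thus $G_\sigma$ is a quasiregular map of degree two, and all its iterates are $2$-quasiregular.

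Every orbit eventually avoids the sets $Z_i$. The pullbacks of the standard conformal structure under the iterates thus stabilize pointwise. The limit is an invariant structure of dilatation at most $2$, which is standard near $0$. By the Measurable Riemann Mapping Theorem, $G_\sigma$ is conjugate to a quadratic polynomial. Its multiplier at the fixed point corresponding to $0$ is $\lambda$. So $G_\sigma=\Phi_\sigma\circ P\circ\Phi_\sigma^{-1}$, where $\Phi_\sigma$ is $2$-quasiconformal and fixes $0$.

Every point of $\Phi_\sigma(\ov\Delta)$ is recurrent, so this set is disjoint from the open sets $Z_i$. Hence $\Phi_\sigma$ is conformal in $\Delta$, and $G_\sigma$ is holomorphic near $\Phi_\sigma(\ov\Delta)$. This shows that $G_\sigma$ is a model.

The function $G_\sigma(z)$ is jointly holomorphic near the points $(\sigma,z)$ with $z\in K_{G_\sigma}$. So the critical point and its iterates $h_{G_\sigma}(\lambda^j)$, $j\ge0$, are holomorphic in $\sigma$. They are bounded by $3$, and the Schwarz Lemma gives
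$$|h_{G_1}(\lambda^j)-h_{G_0}(\lambda^j)|\le6e^{-E_n/4}.$$
By density this holds on the unit circle, and hence in the disk.
\end{proof}

\section{Reducing a recurrence to one dimension}\label{sec:newton}

\subsection{Recurrences near the Siegel disk}
Fix a model $F$ which is holomorphic in $N(\delta)$. Let $\cD(k,\delta)$ be the set of vectors $(z_0,z_{-1},\dots,z_{-k})$ at distance less than $\delta$, in the sup norm, from an orbit segment of $F|_K$. Let $\cO(\delta)\subset\ell^\infty(\ZZ)$ be the $\delta$-neighborhood of the set of two-sided orbits of $F|_K$.

\begin{defn}
A \emph{recurrence} of depth $k\ge10$ and width $\delta$ is a pair $(f,R)$ of holomorphic functions on $N(\delta)$ and $\cD(k,\delta)$ respectively, such that
\begin{equation}\label{jet}
f(w)=\lambda w+O(w^2),\qquad R(w,\lambda^{-1}w,\dots,\lambda^{-k}w)=O(w^2).
\end{equation}
Its \emph{defect} at $z\in\cO(\delta)$ is the sequence
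$$\cE(z)_t=z_{t+1}-f(z_t)-R(z_t,\dots,z_{t-k}).$$
\end{defn}

\begin{thm}\label{th:newton}
There are a moderate function $L=L(k)$ and an absolute constant $A_0$ with the following property. Let $\delta\le1/L$ and $\beta=(\delta/L)^{A_0}$. Let $(f,R)$ be a recurrence of depth $k$ and width $\delta$ with
$$|f-F|\le\beta,\qquad |R|\le\eps\le\beta .$$
Then there are a recurrence $(\tl f,\tl R)$ of depth $4k$ and width $\tl\delta=\delta/L$, and a holomorphic function $U(w)=O(w^2)$ in $N(\tl\delta)$, such that
$$|\tl f-f|,\ |U|,\ \operatorname{Lip}U\le\eps^{4/5},\qquad |\tl R|\le\eps^{3/2}.$$
Moreover, the map $(Tz)_t=z_t+U(z_{t-k})$ sends $\cO(\tl\delta)$ into $\cO(\delta)$, and the two defects satisfy
\begin{equation}\label{defect}
\|\cE(Tz)\|_\infty\le2\|\tl\cE(z)\|_\infty\qquad\text{for }z\in\cO(\tl\delta).
\end{equation}
\end{thm}

Throughout the proof, $\Lambda=\Lambda(5k)$ is given by Lemma~\ref{orbits}, and $\delta_i=\Lambda^{-20i}\delta$. We take $L\ge\Lambda^{100}$, so that $\tl\delta\le\delta_5$. The notation $x\lesssim y$ means that $x\le(L/\delta)^Cy$ with an absolute exponent $C$. We choose $A_0$ last, so that all such factors are less than $\eps^{-1/20}$.

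\subsection{The cohomological equation}
By Cauchy's estimates, $f$ has a single critical point $\tl c$ in $N(\delta/2)$. It satisfies $|\tl c-c|\le C\beta/\delta$, and $|f'(z)|\ge|z-\tl c|$ in $N(\delta/2)$. Let $1\le i\le5$. By Lemma~\ref{orbits}(b), an orbit of $f$ starting in $N(\delta_i)$ stays within $\Lambda\delta_i$ of an orbit of $F|_K$ for $5k$ steps. By Lemma~\ref{orbits}(a), along any part of such an orbit $w_t=f^t(w)$ we have
\begin{equation}\label{prod}
\Lambda^{-1}\min_t|w_t-\tl c|\le\prod_t|f'(w_t)|\le\Lambda .
\end{equation}
In particular, the function
$$v(w)=R(f^k(w),\dots,f(w),w)$$
is holomorphic in $N(\delta_1)$. It satisfies $|v|\le\eps$ and $v(w)=O(w^2)$.

\begin{prop}\label{cohom}
There are holomorphic functions $g,U=O(w^2)$ in $N(\delta_3)$, with $|g|,|U|\lesssim\eps$, such that
\begin{equation}\label{cohomeq}
v(w)=g(f^k(w))+U(f(w))-f'(f^k(w))\,U(w)\qquad\text{in }N(\delta_4).
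\end{equation}
\end{prop}
\begin{proof}
Write $dU(w)=U(f(w))-f'(f^k(w))U(w)$. For a function $\varphi$, put
$$\varphi^{[j]}(w)=\varphi(w_j)\prod_{l=j+1}^kf'(w_l),\qquad U_j^\varphi(w)=\varphi(w_j)\prod_{l=j+1}^{k-1}f'(w_l).$$
Then $\varphi^{[k]}=\varphi\circ f^k$, and
\begin{equation}\label{shift}
\varphi^{[j+1]}-\varphi^{[j]}=dU_j^\varphi\qquad(0\le j<k).
\end{equation}
So it is enough to write $v$ as a sum of functions $\varphi^{[j]}$. We would like to divide $v$ by $\Pi(w)=\prod_{l=1}^kf'(w_l)$, and must first deal with the zeros of $\Pi$.

\emph{The zeros of $\Pi$.} Let $D_i=B(c_{-i},\Lambda^5\delta_2)$ for $1\le i\le k$, and let $D_i'$ be the concentric disk of half the radius. For $w\in D_i$ and $l\ne i$, $0\le l\le k$, Lemma~\ref{orbits}(a) gives $|w_l-\tl c|\ge1/(2\Lambda)$. In particular, the disks $D_i$ are disjoint. By (\ref{prod}) and Cauchy's estimate,
$$|(f^i)'|\ge1/(2\Lambda^2),\qquad |(f^i)''|\le C\Lambda/\delta_1\qquad\text{in }D_i .$$
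Thus $|f^i(w)-f^i(w')|\ge|w-w'|/(4\Lambda^2)$ in $D_i$. Since $|f^i(c_{-i})-\tl c|\lesssim\beta$, there is exactly one point $x_i\in D_i$ with $f^i(x_i)=\tl c$, and $|x_i-c_{-i}|<\delta_2$. It is the only zero of $\Pi$ in $D_i$, and it is simple. Also, $|w_i-\tl c|\ge\delta_2$ on $D_i\setminus D'_i$. The same inequality holds on $N(\delta_2)\setminus D_i'$, by Lemma~\ref{orbits}(b),(c). By (\ref{prod}),
\begin{equation}\label{lower}
|\Pi|\ge\delta_2/\Lambda\quad\text{on }\Big(N(\delta_2)\cup\bigcup_iD_i\Big)\setminus\bigcup_iD_i' .
\end{equation}

\emph{A peak function at the critical point.} The other preimage $2p_0-\Delta$ of $\Delta$ under $P$ is disjoint from $\ov\Delta$. Take $s$ moderately small in terms of $1/k$, and put $\xi=\Phi(2p_0-h(1-s))$. By tameness we can arrange that $|\xi-c|\le\Lambda^{-10}$. By Koebe's theorem, $\dist(\xi,K)\ge s^4/C$. Increase $L$ so that $\dist(\xi,K)\ge2/L$. Then
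$$G(z)=\frac{\tl c-\xi}{z-\xi}$$
is holomorphic and bounded by $L$ in $N(\delta)$. Moreover, $G(\tl c)=1$, and $|G(f^l(\tl c))|\le6\Lambda^{-9}$ for $1\le l\le k$.

\emph{Interpolation.} Consider the matrix $(G^{[j]}(x_i))_{1\le i,j\le k}$. Its entries vanish for $j<i$. By (\ref{prod}), their moduli are at least $1/(2\Lambda^2)$ for $j=i$, and at most $6\Lambda^{-8}$ for $j>i$. Since $k\le\Lambda$, the matrix is diagonally dominant. So there are numbers $b_j$, with $|b_j|\le4\Lambda^2\eps$, such that $v-\sum_jb_jG^{[j]}$ vanishes at every $x_i$. The function
$$\varphi=\Big(v-\sum_jb_jG^{[j]}\Big)\Big/\Pi$$
is holomorphic in $N(\delta_2)$. By (\ref{lower}) and the Maximum Principle in the disks $D_i$, we have $|\varphi|\lesssim\eps$.

Now $v=\varphi^{[0]}+\sum_jb_jG^{[j]}$. By (\ref{shift}), equation (\ref{cohomeq}) holds with
$$g=\varphi+G\sum_{j=1}^kb_j,\qquad U=-\sum_{l=0}^{k-1}U_l^\varphi-\sum_{j=1}^kb_j\sum_{l=j}^{k-1}U_l^G .$$

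\emph{Normalization.} For an affine function $\alpha$, we have $d(\alpha\circ f^k)=(\alpha\circ f-f'\alpha)\circ f^k$. We may thus replace $U$ by $U-\alpha\circ f^k$, and $g$ by $g+\alpha\circ f-f'\alpha$. Choose $\alpha$ to make $U=O(w^2)$; its coefficients are $\lesssim\eps$. Then (\ref{cohomeq}) forces $g=O(w^2)$.
\end{proof}

\subsection{The change of coordinates}
\begin{proof}[Proof of Theorem~\ref{th:newton}]
Take $g$ and $U$ from Proposition~\ref{cohom}, and set $\tl f=f+g$. The bounds on $\tl f-f$, $U$ and $\operatorname{Lip}U$ follow from that proposition and Cauchy's estimate. They imply that $T(\cO(\tl\delta))\subset\cO(\delta)$. Direct substitution gives
\begin{equation}\label{sub}
\cE(Tz)_t=z_{t+1}-\tl f(z_t)-Q_t(z),\qquad Q_t(z)=Q(z_t,\dots,z_{t-2k}),
\end{equation}
where
\begin{align*}
Q(z_0,\dots,z_{-2k})={}&f(z_0+U(z_{-k}))-f(z_0)-g(z_0)-U(z_{1-k})\\
&+R\big(z_0+U(z_{-k}),\dots,z_{-k}+U(z_{-2k})\big).
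\end{align*}
We have $|Q|\lesssim\eps$ in $\cD(2k,\delta_4)$. Hence the differential of $Q$, in the sup norm, is $\lesssim\eps$ in $\cD(2k,\delta_4/2)$. On orbit segments of $f$, the terms of first order cancel by (\ref{cohomeq}), and so
\begin{equation}\label{onshell}
|Q|\lesssim\eps^2\quad\text{on the orbit segments of $f$ in }\cD(2k,\delta_4).
\end{equation}

To make the remainder quadratically small on an open set, we substitute the recurrence into itself. For $z\in\cD(4k,\tl\delta)$, define
$$y_{-2k}=z_{-2k},\qquad y_{t+1}=\tl f(y_t)+Q_t(z)\quad(-2k\le t<0),\qquad \tl R(z)=Q(y_0,\dots,y_{-2k}).$$
By Lemma~\ref{orbits}(b), both $y$ and the $f$-orbit of $z_{-2k}$ stay within $\Lambda\delta_5$ of an orbit of $F|_K$ which is $\tl\delta$-close to $z$. In this neighborhood, Lemma~\ref{orbits}(a) bounds by $\Lambda$ the products of the local Lipschitz constants of $f$, and of $\tl f$. Hence $y$ differs from the $f$-orbit of $z_{-2k}$ by $\lesssim\eps$. With (\ref{onshell}), this gives $|\tl R|\lesssim\eps^2$, and so $|\tl R|\le\eps^{3/2}$.

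If $z_t=\lambda^tw$, then $Q_t(z)=O(w^2)$ and $y_t=z_t+O(w^2)$. So $(\tl f,\tl R)$ satisfies (\ref{jet}).

It remains to prove (\ref{defect}). Let $z\in\cO(\tl\delta)$ and $e=\cE(Tz)$. By (\ref{sub}),
$$y_{t+1}-z_{t+1}=\tl f(y_t)-\tl f(z_t)-e_t,$$
and hence $|y_t-z_t|\le2k\Lambda\|e\|_\infty$. Therefore $|\tl R(z)-Q_0(z)|\le\|e\|_\infty/2$. Since $e_0=\tl\cE(z)_0+\tl R(z)-Q_0(z)$, we obtain $|e_0|\le\|\tl\cE(z)\|_\infty+\|e\|_\infty/2$. The same holds at every index, which proves (\ref{defect}).
\end{proof}

\section{Siegel disks of dissipative maps}\label{sec:main}

We first treat recurrences of arbitrary order, and then specialize to H\'enon maps.

\begin{thm}\label{th:main}
For every $\theta\in\cA$ and $d\ge1$ there is $\eps_0>0$ with the following property. Let $R$ be holomorphic in $(\DD_3)^{d+1}$, with $|R|\le\eps\le\eps_0$ and $R(w,\lambda^{-1}w,\dots,\lambda^{-d}w)=O(w^2)$. Then there is a continuous function $X$ on $\ov\DD$, holomorphic in $\DD$, such that $X(0)=0$, $X'(0)\ne0$, $|X-h|\le C\eps^{1/5}$, and
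\begin{equation}\label{functional}
X(\lambda\zeta)=P(X(\zeta))+R\big(X(\zeta),X(\lambda^{-1}\zeta),\dots,X(\lambda^{-d}\zeta)\big).
\end{equation}
The function $X$ is tame, and it is H\"older if $\theta$ is of bounded type. Its restriction to the unit circle is not $C^1$.
\end{thm}

\begin{proof}
Let $A\ge2$ be such that the function $M$ of Theorem~\ref{th:barrier} satisfies $M(x)\le\exp((\log x)^A)$. Set
$$a=\frac1{4A},\qquad E_0=\log\frac1\eps,\qquad E_{n+1}=E_n^{1/(2a)},\qquad w_n=\exp(-E_n^a).$$
Note that $E_{n+1}\ge E_n^2$ and $w_{n+1}=\exp(-E_n^{1/2})$. All estimates below hold once $E_0$ is large enough.

\smallskip
\emph{The induction.} We construct models $F_n$ as in Proposition~\ref{straight}, with $F_n$ holomorphic in the $w_n$-neighborhood of $K_{F_n}$. We also construct recurrences $(F_n,R_n)$, relative to $F_n$, of width $w_n$ and depth at most $E_n^8$, with $|R_n|\le e^{-E_n}$. We start with $(P,R)$.

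Given $(F_n,R_n)$, write $E=E_n$ and $E'=E_{n+1}$. Let $m_n$ be the least integer with $(3/2)^{m_n}E\ge2E'$. We apply Theorem~\ref{th:newton} $m_n$ times in succession, always relative to the model $F_n$. Let us check its hypotheses. Since $4<(3/2)^{7/2}$, the depth never exceeds
$$4^{m_n}E^8\le4(2E'/E)^{7/2}E^8\le(E')^8 .$$
So $m_n$ and all the values of $\log L$ are bounded by a power of $\log E$. Consequently the width stays above $w_n^2$, and $\beta$ stays above $\exp(-3A_0E^a)$. The remainders are at most $e^{-E}$, and the total change of the one-dimensional map is at most $2e^{-4E/5}$. Both are much smaller than $\beta$, as required.

We obtain a recurrence $(F_n+g,\hat R)$ of width $w_n^2$, with
$$|g|\le2e^{-4E/5},\qquad |\hat R|\le e^{-2E'} .$$
Take a barrier $(Z_n,V_n,\rho_n)$ for $F_n$ at scale $\delta=w_n^2/2$. By the choice of $a$,
$$\rho_n\ge\exp\big(-(2E^a+1)^A\big)\ge\exp(-E^{1/3}).$$
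Theorem~\ref{th:barrier}(iii), applied to a multiple of $g$, gives a function $r_n$ with
$$\|r_n\|\le2\rho_n^{-5}e^{-4E/5}\le e^{-E/2},\qquad |g-r_n|\le e^{-1/(3\delta)}\le e^{-2E'}\ \text{ in }N(\rho_n).$$
Define
$$F_{n+1}=F_n+r_n,\qquad R_{n+1}(z_0,z_{-1},\dots)=\hat R(z_0,z_{-1},\dots)+(g-r_n)(z_0).$$
By Proposition~\ref{straight}, $F_{n+1}$ is a model and $|h_{F_{n+1}}-h_{F_n}|\le e^{-E/5}$. Since $w_{n+1}+e^{-E/5}<\rho_n$, the pair $(F_{n+1},R_{n+1})$ is a recurrence of width $w_{n+1}$ relative to $F_{n+1}$. We have $|R_{n+1}|\le e^{-E'}$, and the defect is the same as that of $(F_n+g,\hat R)$. This completes the induction.

\smallskip
\emph{The limit.} The maps $F_n$ converge in $C^2$ on compact sets to a map $F_\infty$. The maps $h_{F_n}$ converge uniformly to a map $h_\infty$, which is holomorphic in $\DD$. We have $|h_\infty-h_{F_n}|\le2e^{-E_n/5}$, and
\begin{equation}\label{limit}
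h_\infty(\lambda\zeta)=F_\infty(h_\infty(\zeta)),\qquad DF_\infty(h_\infty(1))=0 .
\end{equation}

Number consecutively all the changes of variables $T_1,T_2,\dots$ supplied by Theorem~\ref{th:newton}. Identify a function $W$ on $\ov\DD$ with the sequences $(W(\lambda^t\zeta))_{t\in\ZZ}$. Then
$$T_iW(\zeta)=W(\zeta)+U_i(W(\lambda^{-k_i}\zeta)),\qquad |U_i|,\ \operatorname{Lip}U_i\le\eta_i .$$
The sum of the numbers $\eta_i$ from stage $n$ onwards is at most $3e^{-4E_n/5}$. This sum, and the distance from $h_\infty$ to $h_{F_n}$, are much smaller than the widths used at stage $n$. Therefore all compositions $T_{i+1}\circ\dots\circ T_j(h_\infty)$ are defined. As $j\to\infty$, they converge uniformly to functions $X_i$, holomorphic in $\DD$ and vanishing at $0$. We have $X_{i-1}=T_iX_i$ and $X_i\to h_\infty$.

Set $X=X_0$. Then $|X-h|\le C\eps^{1/5}$, and in particular $X'(0)\ne0$. The defect of $(F_n,R_n)$ at $h_\infty$ is at most $Ce^{-E_n/2}$. Apply to $h_\infty$ the changes of variables of the first $n$ stages. By (\ref{defect}), the defect of $(P,R)$ at the resulting function is at most
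$$C\,2^{m_0+\dots+m_{n-1}}e^{-E_n/2}\le CE_n^3\,e^{-E_n/2}.$$
Letting $n\to\infty$, we obtain (\ref{functional}).

\smallskip
\emph{Regularity.} The Lipschitz bounds give
$$|X(\zeta)-X(\zeta')|\le\prod_i(1+\eta_i)\,\sup_t|h_\infty(\lambda^t\zeta)-h_\infty(\lambda^t\zeta')| .$$
The map $h_\infty$ is a limit of compositions of $h$ with uniformly H\"older maps. So $X$ is tame, and it is H\"older whenever $h$ is.

For a function $W$ on the unit circle, put $D_sW(\zeta)=(W(e^{is}\zeta)-W(\zeta))/s$. Then
$$D_sX_{i-1}=(I+S_i^s)D_sX_i,$$
where the operator $S_i^s$ on $C(\partial\DD)$ is a rotation followed by multiplication by a divided difference of $U_i$. We have $\|S_i^s\|\le\eta_i$, and $S_i^s$ has a limit in norm as $s\to0$. Hence
$$D_sX=S^sD_sh_\infty,\qquad S^s=(I+S_1^s)(I+S_2^s)\cdots,$$
and $S^s$ converges in norm to an invertible operator as $s\to0$.

Suppose that $X$ is $C^1$ on the circle. Then $D_sh_\infty$ converges uniformly, so $h_\infty$ is $C^1$ on the circle as well. By (\ref{limit}) and the Chain Rule, its tangential derivative vanishes at $\lambda^t$ for all $t\ge1$. These points are dense, so $h_\infty$ is constant. This is impossible, as $h_\infty$ is close to $h$.
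\end{proof}

\begin{thm}\label{th:henon}
For every $\theta\in\cA$ there is $\mu_0>0$ such that the following holds for $0<|\mu|<\mu_0$. The linearization $\zeta\mapsto\phi(\zeta,0)$ of $H_{\lambda,\mu}$ extends to a homeomorphism $\ov\DD\to\ov{\Delta_{\lambda,\mu}}$. In particular, the boundary of the Siegel disk is a Jordan curve, on which $H_{\lambda,\mu}$ is topologically conjugate to the rotation by $\theta$. The conjugacy is not $C^1$. If $\theta$ is of bounded type, the extension is H\"older.
\end{thm}
\begin{proof}
Apply Theorem~\ref{th:main} to $R(x_0,x_{-1})=\mu(x_0-\lambda x_{-1})$. The map
$$\Xi(\zeta)=(X(\zeta),X(\lambda^{-1}\zeta))$$
is continuous on $\ov\DD$, and satisfies $H_{\lambda,\mu}(\Xi(\zeta))=\Xi(\lambda\zeta)$.

It is injective. Indeed, suppose that $\Xi(\zeta)=\Xi(\zeta')$. Iterating, we get $\Xi(u\zeta)=\Xi(u\zeta')$ for $u=\lambda^t$, $t\ge0$. This identity extends to $|u|=1$ by density, and to $|u|\le1$ by the Maximum Principle. Differentiating at $u=0$ gives $\zeta=\zeta'$.

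It remains to identify $\Xi(\DD)$ with $\Delta_{\lambda,\mu}$. A formal solution of the linearization equation is determined by its linear term. So $\phi(\zeta,0)=\Xi(\alpha\zeta)$ near $0$, for some $\alpha\ne0$. Since $X$ is not $C^1$ on the unit circle, its radius of convergence is $1$. Hence $|\alpha|\le1$.

Conversely, $\Xi$ is an immersion in $\DD$, because the zeros of $\Xi'$ form a rotation-invariant set and $\Xi'(0)\ne0$. The dynamics along $\Xi(\DD)$ is a rotation, and the Jacobian has modulus $|\mu|<1$. So the invariant closed subdisks of $\Xi(\DD)$ are normally attracting. The strong stable manifolds of the points of $\Xi(\DD)$ thus fill a neighborhood of $\Xi(\DD)$ in which forward orbits are bounded. Therefore $\Xi(\DD)$ lies in the Fatou component $\phi(\DD\times\CC)$. Its points are recurrent, and the only recurrent points of this component are those of $\Delta_{\lambda,\mu}$. It follows that $|\alpha|=1$. All the claims now follow from Theorem~\ref{th:main}.
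\end{proof}

\appendix
\section{Proof of Proposition~\ref{tame}}\label{app}

Write $\mathcal K_\chi$ for the pointwise dilatation of a homeomorphism $\chi$. We use the following results of Petersen and Zakeri: the surgery construction, Theorem B, and the properties of Yoccoz's extension in \S6 of \cite{PZ}, in particular Theorem 6.5.

\begin{thm}[\cite{PZ}]\label{th:PZ}
Suppose that $\log a_n=O(\sqrt n)$. There are David homeomorphisms $\Theta:\ov\DD\to\ov\DD$ and $\varphi:\hat\CC\to\hat\CC$, with $\varphi(\infty)=\infty$, such that $h=\varphi\circ\Theta^{-1}$. Moreover, there are $C>0$ and $\sigma,\beta\in(0,1)$ such that:
\begin{enumerate}
\item for every $n$, outside a set of area at most $C\sigma^n$ (the cells of level $n$ and higher), we have $\mathcal K_\Theta\le C(1+\max_{j\le n+1}\log^2a_j)$;
\item $\area\{\mathcal K_\varphi>t\}\le C(\area\{\mathcal K_\Theta>t\})^\beta$ for $t\ge1$.
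\end{enumerate}
\end{thm}

For $\theta\in\cA$, put $b=2\gamma$; we may assume that $0<b<1$. Theorem~\ref{th:PZ} shows that both $\Theta$ and $\varphi$ satisfy
\begin{equation}\label{tail}
\area\{\mathcal K_\chi>t\}\le C\exp(-t^{1/b}/C).
\end{equation}
The next lemma is a variant of the standard estimates for mappings of finite distortion \cite{Dav,AIM}. Distances and areas are spherical.

\begin{lem}\label{finite}
Let $\chi$ be a homeomorphism of the sphere of class $W^{1,1}$, with $|D\chi|^2\le\mathcal K_\chi J_\chi$ almost everywhere. If (\ref{tail}) holds, then $\chi$ and $\chi^{-1}$ are tame.
\end{lem}
\begin{proof}
By (\ref{tail}), for small $r$ we have
\begin{equation}\label{avg}
\int_{B(x,r)}\mathcal K_\chi\le Cr^2(\log1/r)^b .
\end{equation}
Fix a small $r_0$, and let $S_t=\partial B(x,t)$. By the length--area inequality, the family of curves $\chi(S_t)$, $r<t<r_0$, has modulus at least
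$$\int_r^{r_0}\Big(\int_{S_t}\mathcal K_\chi\Big)^{-1}dt\ \ge\ \frac1C(\log1/r)^{1-b}$$
when $r$ is small. Here we applied (\ref{avg}) and the Cauchy--Schwarz inequality in each dyadic annulus. Therefore
$$\diam\chi(B(x,r))\le C\exp\big(-(\log1/r)^{1-b}/C\big),$$
and $\chi$ is tame.

For the inverse, let $\dist(x,y)=r$ and $\dist(\chi(x),\chi(y))=d$ be small. Choose $d_0$, independent of $x$, so that $\chi^{-1}(B(\chi(x),d_0))\subset B(x,r_0/4)$. Let $u$ be the capacitary potential which equals $1$ on $B(\chi(x),d)$ and $0$ outside $B(\chi(x),d_0)$. Then $v=u\circ\chi$ satisfies
$$\int|\nabla v|^2/\mathcal K_\chi\le C/\log(1/d).$$
By (\ref{avg}) and the Cauchy--Schwarz inequality, for $r/2\le t\le r_0$ we have
$$\frac1t\int_{B(x,t)}|\nabla v|\le\omega:=C(\log1/r)^{b/2}(\log1/d)^{-1/2}.$$
So we can choose a circle around $x$ in each dyadic annulus between the radii $r/2$ and $r_0$, and radial segments joining consecutive circles, on each of which $v$ oscillates by at most $C\omega$. The innermost circle meets a continuum, joining $x$ to $y$, on which $v=1$. On the outermost circle $v=0$. Hence $1\le C\omega\log(1/r)$. That is, $\log(1/d)\le C(\log1/r)^{2+b}$, and so $\chi^{-1}$ is tame.
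\end{proof}

The lemma applies to $\varphi$. It also applies to $\Theta$, and to the self-map $\chi=\psi^{-1}\circ\varphi$ of $\hat\CC\setminus\DD$, once these are extended by reflection in the unit circle. Indeed, the extensions are homeomorphisms which satisfy (\ref{tail}). They belong to $W^{1,1}$, since their dilatations and Jacobians are integrable on each side of the circle. As $h=\varphi\circ\Theta^{-1}$ and $\psi=\varphi\circ\chi^{-1}$, Proposition~\ref{tame} follows.\qed

\end{document}
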